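# Hardness Escalation for Dag-Like Proofs of Subquadratic Rank

Claude

*Autonomous unpublished manuscript*

**Abstract**

We convert any CNF formula of large Sherali–Adams degree into a formula that is hard for dag-like semantic proofs of bounded rank. The lines of the proof may come from any fixed family of Boolean functions with short descriptions. Examples are the degree $k$ polynomial inequalities of Th($k$) proofs, for any $k$, and Boolean circuits of any fixed polynomial size.

Our main results are the following:

- For every $k$ there are CNF formulas with $N$ variables and $N^{O(k)}$ clauses for which every Th($k$) refutation with $S$ lines and rank $r$ has $r\log S=\Omega(N^2)$. Thus dag-like refutations of rank $N^{2-\epsilon}$ have size $2^{\Omega(N^\epsilon)}$, and those of linear rank have size $2^{\Omega(N)}$.
- The same holds, for formulas of size $(sN)^{O(1)}$, when lines are arbitrary circuits of size $s$. This covers Frege proofs of line size $s$.
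- In both results $r$ can be replaced by the logarithm of the size of the tree into which the proof unfolds. Tree-like refutations therefore have size $2^{\Omega(N)}$.
- A similar trade-off holds for $T^{cc}(2)$ proofs, whose lines have efficient two-party randomized protocols.

We do not obtain a lower bound for dag-like proofs of unrestricted rank.

## 1 Introduction

A Th($k$) refutation [4] is a sequence of polynomial inequalities of degree at most $k$. Each is an input clause or follows, over Boolean points, from two earlier inequalities. These proofs contain the degree $k$ versions of Cutting Planes and of the Lovász–Schrijver systems. Beame, Huynh and Pitassi [3] proposed *hardness escalation* as a way to prove lower bounds for them: one starts with a formula that is hard for a weak system and replaces each variable by a gadget. Their method uses multiparty communication complexity. It addresses rank and tree-like size, for $k$ below $\log\log n$.

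Among the problems left open in [3] are to reach larger $k$ and to reach dag-like size. The second is also singled out in the survey [22]. Every unsatisfiable formula in $N$ variables has a refutation of rank $N$, so rank bounds say nothing about proofs of larger rank. A dag-like proof of rank $N$ may unfold into a tree of size $2^N$, so tree-like size bounds say nothing about such proofs either.

In this paper we prove exponential lower bounds for dag-like proofs whose rank may be almost quadratic. A simplified form of the main result is the following.

**Theorem 1.1.** *For every $k\ge1$ and every sufficiently large $n$ there is an unsatisfiable CNF formula $G$, with $N=\Theta(nk\log(nk))$ variables and $N^{O(k)}$ clauses, such that every Th($k$) refutation of $G$ with $S$ lines and rank $r$ satisfies*
$$r\log S=\Omega(N^2).$$
*All implied constants are absolute.*

The bound on the product is optimal, since exhaustive search has $r=N$ and $\log S\le N+1$. The theorem falls short of a full answer to the question in [3]: it gives nothing once the rank reaches $N^2$.

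The only property of polynomial inequalities that we use is that they define few Boolean functions. The general statement, Theorem 3.4, starts from any formula of large Sherali–Adams degree and applies to any small family of lines. There is no limit on $k$, and the lines may even be general circuits.

The proof constructs a signed measure on assignments. It gives the whole space mass about 1, and it gives almost no mass to the assignments that falsify any one input clause. It is nonnegative, up to an error of $2^{-\Omega(N)}$, on every set decided by $\Omega(N)$ adaptive queries to lines. Following a refutation for $\Omega(N)$ steps then costs only a factor of $S$ in mass. After those steps we discard the path and keep only the line we have reached. This can be repeated $\Omega(N/\log S)$ times.

**Related Work on Hardness Escalation** Critical block sensitivity [18, 15] gives rank and tree-like size bounds for Th($k$) through communication complexity. De Rezende, Engström, Ghannane and Risse [21] recently proved superpolynomial tree-like bounds for Th($k$) with polynomially large $k$, and for Frege proofs of bounded line size. Theirs is the closest earlier work, and it also exploits the small number of possible lines. Our bounds are exponential and dag-like, though our formulas are polynomially larger than the lines while theirs are only slightly larger. Signed measures are used for proof size lower bounds in [23].

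Unrestricted dag-like lower bounds are known for Th(1) by lifting from resolution width [12]. A recent preprint [25] announces them for syntactic Lovász–Schrijver proofs with squares. Neither covers Th(2).

The idea of restarting an argument from the line just reached comes from work on resolution over parities [1, 10]. There it was pushed to almost quadratic depth [5, 8], before Braun [6] removed the depth restriction by an algebraic method. The restarts in those papers rely on the linear structure of the lines. We show that a signed measure can take the place of that structure. Our construction of the measure adapts the junta approximations of [14, 19] and the density-restoring partition of [16].

**Outline of the Paper** Section 2 gives definitions and the base formulas. Section 3 proves the escalation theorem. Section 4 applies it to threshold and Frege proofs and derives separations. Section 5 treats $T^{cc}(2)$, and Section 6 discusses what remains.

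## 2 Preliminaries

Logarithms are base 2. For a partial assignment $\rho$, we write $|\rho|$ for the number of variables it sets and $1_\rho$ for the indicator of its extensions. For $Q\subseteq[n]$ let $\chi_Q(z)=\prod_{i\in Q}(-1)^{z_i}$.

### 2.1 Proof Systems and Their Complexity Measures

**Definition** Let $\mathcal L$ be a family of Boolean functions of the variables of a CNF formula $G$. An *$\mathcal L$-refutation* of $G$ is a sequence of *lines* that ends with the constant false. Each line is either a clause of $G$, or a member of $\mathcal L$ implied by at most two earlier lines, its *premises*. A line without premises is thus a clause of $G$ or a tautology.

We assume that every line is used in deriving the last one. The *size* $S$ is the number of lines, and the *rank* $r$ is the length of a longest path in the dag of inferences. Deriving each line afresh at every use turns the dag into a tree. The number of nodes of that tree is the *unfolded size* $\tau$. We have
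$$S\le\tau\le2^{r+1},$$
and $S=\tau$ for tree-like refutations.

For a line $u$, let $A_u$ be the set of assignments that falsify it, and let $\tau(u)$ be the unfolded size of its derivation.

Th($k$) is the case where $\mathcal L$ consists of the functions $[p\ge0]$ for real polynomials $p$ of degree at most $k$. The following count is due to Chow [9].

**Proposition 2.1.** *There are at most $2^{(N+1)^{k+1}}$ such functions of $N$ variables.*

*Proof.* For each of the at most $(N+1)^k$ multilinear monomials of degree at most $k$, record its sum over the points where $f=[p\ge0]$ is 1. Each sum lies in $\{0,\dots,2^N\}$.

Suppose that a Boolean function $f'$ has the same sums. Then $\sum_x(f(x)-f'(x))p(x)=0$, and every term is nonnegative. Hence $f$ and $f'$ differ only where $p=0$, and there $f=1$. The constant monomial now gives $f=f'$. □

In a $T^{cc}(2,C)$ refutation [3], every line has a $C$-bit two-party randomized protocol of error at most $1/3$, under every partition of the variables. $T^{cc}(2)$ is the case of polylogarithmic $C$.

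### 2.2 Pseudo-Distributions

**Definition** Let $F$ be a CNF formula in $n$ variables, and let $1\le d\le n$. A *degree $d$ pseudo-distribution* for $F$ is a function $\psi:\{0,1\}^n\to\mathbb R$ whose functional $\tilde{\mathbb E}[h]=\sum_z\psi(z)h(z)$ satisfies:

- $\tilde{\mathbb E}[1]=1$;
- $\tilde{\mathbb E}[1_\rho]\ge0$ whenever $|\rho|\le d$;
- $\tilde{\mathbb E}[1_\rho]=0$ whenever $|\rho|\le d$ and $\rho$ falsifies a clause of $F$.

These are the usual witnesses that $F$ has no Sherali–Adams refutation of degree $d$. We write $\|\psi\|_1=\sum_z|\psi(z)|$.

**Proposition 2.2.** *If $F$ has a degree $d$ pseudo-distribution, then it has one with $\|\psi\|_1\le(n+1)^{d/2}$.*

*Proof.* Replace $\psi$ by $2^{-n}\sum_{|Q|\le d}\tilde{\mathbb E}[\chi_Q]\chi_Q$. This does not change $\tilde{\mathbb E}[1_\rho]$ for $|\rho|\le d$. On any $d$ variables $\tilde{\mathbb E}$ is a true expectation, so $|\tilde{\mathbb E}[\chi_Q]|\le1$ for $|Q|\le d$. There are at most $(n+1)^d$ such $Q$. The bound follows from Cauchy–Schwarz and Parseval's identity. □

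### 2.3 Tseitin Formulas

Fix a constant $\Delta$ for which there are $\Delta$-regular graphs, on every large even number $v$ of vertices, in which each set $U$ of at most $v/2$ vertices has an edge boundary of size $|\partial U|\ge|U|$. Give the vertices charges $f(u)\in\{0,1\}$ with odd sum. The Tseitin formula has one variable for each of the $n=\Delta v/2$ edges. It states that the sum modulo 2 of the edges at each vertex equals the charge there. It is an unsatisfiable $\Delta$-CNF formula with $O(n)$ clauses.

The pseudo-distribution below agrees in low degree with the standard one [17, 24]. The bound on its norm is needed only in Section 5.

**Proposition 2.3.** *For $1\le d<v/4$, the Tseitin formula has a degree $d$ pseudo-distribution with $\|\psi\|_1\le2^{O(1+d^2/n)}$.*

*Proof.* We use the following theorem of Coppersmith and Rivlin [26], in the form stated in [7]. A polynomial of degree $d\le M$ that is bounded by 1 in absolute value on $\{0,\dots,M\}$ is bounded by $2^{O(1+d^2/M)}$ on $[0,M]$.

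Let $p$ have degree at most $d$ and be bounded by 1 on the odd integers in $[1,v]$. The theorem bounds $p$ on the interval that they span. The extremal property of Chebyshev polynomials extends the bound to the point 0, at the cost of a factor $2^{O(d/\sqrt v)}$. Thus $|p(0)|\le2^{O(1+d^2/n)}$. By duality there are reals $\alpha_j$, for odd $j\in[1,v]$, such that
$$\sum_j|\alpha_j|\le2^{O(1+d^2/n)}\qquad\text{and}\qquad\sum_j\alpha_jp(j)=p(0)\quad\text{whenever }\deg p\le d.$$

For odd $j$, let $\nu_j$ be the following distribution. Choose a uniform set $W$ of $j$ vertices, and then a uniform assignment that violates the constraints at exactly the vertices of $W$. Put $\psi=\sum_j\alpha_j\nu_j$.

Let $Q$ be a set of at most $d$ edges. For each $W$ the assignments form a coset of the cycle space, so $\tilde{\mathbb E}[\chi_Q]=0$ unless $Q$ is a cut. If $Q=\partial U$ with $U$ the smaller side, then $|U|\le d$ and
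$$\mathbb E_{\nu_j}[\chi_Q]=(-1)^{f(U)}\,\mathbb E_W(-1)^{|U\cap W|}=(-1)^{f(U)}\sum_{i\le|U|}(-2)^i\binom{|U|}{i}\frac{\binom ji}{\binom vi},$$
where $f(U)=\sum_{u\in U}f(u)$. The last sum is a polynomial in $j$ of degree at most $d$, and its value at 0 is 1. Hence $\tilde{\mathbb E}[\chi_{\partial U}]=(-1)^{f(U)}$.

Now fix a set $I$ of at most $d$ edges. The cuts contained in $I$ form a vector space. Since $2d<v/2$, the smaller side of a sum of two such cuts is the symmetric difference of their smaller sides. So $\partial U\mapsto(-1)^{f(U)}$ is a character of this space. It follows that the marginal of $\psi$ on $I$ is uniform on the solutions of the equations $\chi_{\partial U}=(-1)^{f(U)}$ with $\partial U\subseteq I$. These equations include the constraint of every vertex whose edges all lie in $I$. □

## 3 Hardness Escalation for Dag-Like Proofs

### 3.1 Lifting by Tables

Let $F$ be an unsatisfiable CNF formula in $z_1,\dots,z_n$ with clauses of size at most $t$. Let $m=2^b$. For each $i$ we introduce a *pointer* $x_i\in[m]$, written with $b$ Boolean variables, and a *table* $y_i\in\{0,1\}^m$. Together they encode the assignment $z(x,y)$ whose $i$-th bit is $y_{i,x_i}$.

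The formula $\mathrm{Lift}_m(F)$ has one clause for each clause of $F$ and each choice of pointer values $a_i$ for its variables. This clause says that if those pointers take the values $a_i$, then the bits $y_{i,a_i}$ satisfy the original clause.

For a fixed value $y$ of the tables, let $F_y$ be the restriction of $\mathrm{Lift}_m(F)$. It is an unsatisfiable CNF formula in the $N=nb$ pointer variables, with at most $|F|m^t$ clauses. Each of its clauses forbids one setting of at most $t$ pointers.

Throughout, $n$ is larger than an absolute constant and
$$m\ge(n+1)^{16},\qquad K=m^{1/4}.$$
In particular $N\le m^{1/8}/8$ and $n(b+1)\le K/2$.

**Overview of the Argument**

We choose $y$ at random and pull a pseudo-distribution for $F$ back along the map $x\mapsto z(x,y)$. This gives a signed measure on pointer assignments. Section 3.2 shows that any one set has almost nonnegative measure, except with probability $2^{-K/2}$ over $y$. When the tables are much longer than the description of a line, this allows a union bound over all conjunctions of $\Omega(db)$ lines. Section 3.3 shows that any such measure forces a trade-off between size and unfolded size. Section 3.4 combines the two.

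### 3.2 Random Tables and Juntas

Let $\mu$ be the uniform measure on $[m]^n$. For $X\subseteq[m]^n$ define
$$h_{X,y}(\zeta)=2^n\Pr_{x\sim\mu}\big[x\in X\text{ and }z(x,y)=\zeta\big].$$

**Lemma 3.1.** *Fix $X\subseteq[m]^n$ and $1\le d\le n$. For all but a $2^{-K/2}$ fraction of the tables $y$,*
$$h_{X,y}=\sum_{|\rho|\le d}c_\rho1_\rho+e,\qquad c_\rho\ge0,\qquad\|e\|_\infty\le12\,m^{-3d/32}.$$
*Moreover:*

*(i) If $x_i$ is constant on $X$, then every $\rho$ with $c_\rho>0$ sets $z_i$ to $y_{i,x_i}$.*

*(ii) If $X=[m]^n$, then $c_\emptyset\ge3/4$.*

*Proof.* We first partition $X$, without reference to $y$. While the part $X'$ not yet used is nonempty, choose a maximal set $I\subseteq[n]$, possibly empty, for which some value $a$ has
$$\Pr_{x\in X'}[x_I=a]\ge m^{-3|I|/4}.$$
Remove the *piece* $P=\{x\in X':x_I=a\}$, and write $I_P=I$. By maximality, for every nonempty $Q$ disjoint from $I_P$ and every value $a'$,
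$$\Pr_{x\in P}[x_Q=a']<m^{-3|Q|/4}.\tag{1}$$

When $P$ is removed we have $\mu(X')m^{-3|I_P|/4}\le\mu(P)\le m^{-|I_P|}$, so $\mu(X')\le m^{-|I_P|/4}$. Apply this to the first piece with $|I_P|=i$. All pieces with $|I_P|=i$ lie in that set $X'$, so
$$\sum_{P:\,|I_P|=i}2^i\mu(P)\le(2m^{-1/4})^i\le m^{-3i/16}.\tag{2}$$

For a piece $P$ and a nonempty set $Q$ disjoint from $I_P$, let
$$\beta_{P,Q}(y)=\mathbb E_{x\in P}\,\chi_Q(z(x,y)).$$
This is a multilinear polynomial of degree $s=|Q|$ in the independent signs $(-1)^{y_{i,a}}$. Its coefficients are the probabilities in (1), so $\|\beta_{P,Q}\|_2\le m^{-3s/8}$. The hypercontractive inequality [20, Theorem 9.21] states that $\|\beta\|_p\le(p-1)^{s/2}\|\beta\|_2$ for $p\ge2$ and $\deg\beta\le s$. Taking $p=K$ gives $\|\beta_{P,Q}\|_K\le m^{-s/4}$. By Markov's inequality,
$$\Pr_y\big[|\beta_{P,Q}|>2m^{-s/4}\big]\le2^{-K}.$$

There are at most $m^n2^n\le2^{K/2}$ pairs $(P,Q)$. So for all but a $2^{-K/2}$ fraction of $y$, none of these events occurs. Fix such a $y$. Since $n\le m^{1/16}$, every piece satisfies $\sum_{|Q|=s}|\beta_{P,Q}|\le2m^{-3s/16}$, and hence
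$$\sum_{Q\ne\emptyset}|\beta_{P,Q}|\le\frac14,\qquad\sum_{|Q|>d/2}|\beta_{P,Q}|\le4m^{-3d/32}.\tag{3}$$

Let $\rho_P$ be the assignment to the variables in $I_P$ that the fixed pointers of $P$ read from $y$. Fourier expansion in the other variables gives
$$h_{X,y}=\sum_P2^{|I_P|}\mu(P)\,1_{\rho_P}\Big(1+\sum_{Q\neq\emptyset}\beta_{P,Q}\chi_Q\Big).$$

We put two kinds of terms into $e$.

- The pieces with $|I_P|>d/2$. By (2) their total weight is at most $2m^{-3d/32}$, and by (3) each bracket is at most 2.
- The terms with $|Q|>d/2$ in the other pieces. By (2) the total weight of all pieces is at most 2, so by (3) these terms contribute at most $8m^{-3d/32}$.

This gives the bound on $e$. What remains of each bracket is
$$\Big(1-\sum|\beta_{P,Q}|\Big)+\sum|\beta_{P,Q}|\,\big(1+\mathrm{sign}(\beta_{P,Q})\chi_Q\big),$$
with both sums over $1\le|Q|\le d/2$. The first term is at least $3/4$. Each function $1\pm\chi_Q$ is a nonnegative combination of indicators of assignments to $Q$. Multiplying by $1_{\rho_P}$ gives a nonnegative combination of functions $1_\rho$ with $\rho\supseteq\rho_P$ and $|\rho|\le d$.

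If $x_i$ is constant on $X$, then (1) forces $i\in I_P$ for every piece, which proves (i). If $X=[m]^n$, there is a single piece and it has $I_P=\emptyset$, which proves (ii). □

### 3.3 From Signed Measures to Size

**Definition** Let $G$ be a CNF formula and $\mathcal L$ a family of lines containing its clauses. A signed measure $\tilde\mu$ on assignments is a *$T$-witness* for $G$ and $\mathcal L$ if:

(a) the set of all assignments has measure at least $1/2$;

(b) for each clause of $G$, the set of assignments that falsify it has measure at most $2^{-T}$;

(c) every set decided by a decision tree of depth at most $T$, whose queries are members of $\mathcal L$, has measure at least $-2^{-T}$.

The next lemma moves from a line to one with a much smaller derivation. Its proof adapts the tree-balancing search of [27].

**Lemma 3.2.** *Consider a refutation of size $S$, and integers $j\ge0$ and $h\ge1$. Let $v$ be a line with $2^{jh}<\tau(v)\le2^{(j+1)h}$. There is a decision tree that makes at most $2(h+\log3S)+1$ queries to lines of the refutation and, on each assignment in $A_v$, outputs a false line $u$ with $\tau(u)\le2^{jh}$.*

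*Proof.* Unfold the derivation of $v$. Call a node *large* if its subtree has more than $2^{jh}$ nodes. The large nodes without large children have disjoint subtrees, so there are fewer than $2^h$ of them. Every large node lies on the path from the root to one of these, and each path has at most $S$ nodes. Keep the large nodes and their children. This leaves a binary tree with fewer than $3S2^h$ nodes, none of whose leaves is large.

We search this tree and maintain a connected part of it. The root of the current part is false, and every discarded child of a node in the current part is true.

Suppose that the current part has $M\ge2$ nodes. Descend from its root, always to the child with the larger subtree, until the subtree has at most $2M/3$ nodes. That subtree has at least $(M-1)/3$ nodes. Query its root. If the line is false, keep only this subtree. Otherwise discard this subtree. In both cases the invariant is preserved, and $M-1$ is multiplied by at most $2/3$.

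After at most $2\log(3S2^h)+1$ queries a single node remains. It is false and all its children are true. By soundness it has no children in the tree we kept, so it is not large. □

**Theorem 3.3.** *Suppose that $G$ and $\mathcal L$ have a $T$-witness, where $T\ge100$. Then every $\mathcal L$-refutation of $G$ with size $S$ and unfolded size $\tau$ satisfies*
$$\log S\cdot\log\tau\ge T^2/100.$$

*Proof.* If $\log3S>T/8$, then $\log\tau\ge\log S\ge T/10$ and we are done. Assume that $\log3S\le T/8$. Put $h=\lfloor T/4\rfloor$ and $\epsilon=2^{-T}$, and define
$$\theta_j=\max\big(\{0\}\cup\{\tilde\mu(A_u):\tau(u)\le2^{jh}\}\big).$$
A line with $\tau(u)=1$ is a clause of $G$ or a tautology, so $\theta_0\le\epsilon$ by (b).

Let $v$ be a line with $2^{jh}<\tau(v)\le2^{(j+1)h}$. Let $V_u$ be the set of assignments in $A_v$ on which the tree of Lemma 3.2 outputs $u$. The sets $V_u$ partition $A_v$, and $V_u\subseteq A_u$.

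To decide membership in $A_u\setminus V_u$, it suffices to query $u$ and $v$ and then run that tree. This takes at most $2(h+\log3S)+3\le T$ queries. By (c),
$$\tilde\mu(V_u)=\tilde\mu(A_u)-\tilde\mu(A_u\setminus V_u)\le\theta_j+\epsilon.$$
There are at most $S$ possible outputs, so $\tilde\mu(A_v)\le S(\theta_j+\epsilon)$. Hence $\theta_{j+1}+\epsilon\le2S(\theta_j+\epsilon)$, and by induction $\theta_j\le2\epsilon(2S)^j$.

Take $J=\lceil(\log\tau)/h\rceil$. Every assignment falsifies the last line, so $\theta_J\ge1/2$ by (a). Therefore
$$J\log2S\ge T-2.$$
This forces $J\ge2$, so $S\ge2$ and $J\le2(\log\tau)/h$. We conclude that
$$\log S\cdot\log\tau\ge h(T-2)/4\ge T^2/100.\qquad\square$$

### 3.4 The Escalation Theorem

**Theorem 3.4.** *There is an absolute constant $c>0$ for which the following holds. Let $F$ be an unsatisfiable CNF formula in $n$ variables that has a degree $d$ pseudo-distribution, where $n$ is sufficiently large. Let $m=2^b\ge(n+1)^{16}$. Let $\mathcal L$ be any family of Boolean functions of $N=nb$ variables with $\log|\mathcal L|\le m^{1/8}$.*

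*With probability at least $1-2^{-K/4}$ over $y$, every $\mathcal L$-refutation of $F_y$ with size $S$, unfolded size $\tau$ and rank $r$ satisfies*
$$(r+1)\log S\ \ge\ \log\tau\cdot\log S\ \ge\ c\,(db)^2.$$

*Proof.* Add to $\mathcal L$ the constant true and all $3^N$ clauses. The enlarged family has at most $2^{m^{1/8}+1}$ members and does not depend on $y$.

Put $T=\lfloor db/40\rfloor$, which is at least 100 for large $n$. Call a set *basic* if it is defined by prescribing the values of at most $T$ members of $\mathcal L$. Since $T\le N\le m^{1/8}/8$, there are at most $2^{(m^{1/8}+2)T}\le2^{K/4}$ basic sets. So with probability at least $1-2^{-K/4}$, the conclusion of Lemma 3.1 holds for every basic set. Fix such a $y$.

By Proposition 2.2 we may assume that $\|\psi\|_1\le m^{d/32}$. Define
$$\tilde\mu(X)=\tilde{\mathbb E}[h_{X,y}].$$
This is a signed measure, because $h_{X,y}$ is additive in $X$. For a basic set $X$, Lemma 3.1 gives
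$$\Big|\tilde\mu(X)-\sum_\rho c_\rho\tilde{\mathbb E}[1_\rho]\Big|\le\eta,\qquad\text{where }\eta=12\,m^{-d/16}.$$
Every term of the sum is nonnegative. Also $\eta\le2^{-2T}$, since $db\ge4000$. We check that $\tilde\mu$ is a $T$-witness.

For (a), the whole space is basic. Lemma 3.1(ii) gives it measure at least $3/4-\eta\ge1/2$.

For (b), let $X$ be the set that falsifies a clause of $F_y$. It is basic. The pointers of some clause of $F$ are constant on $X$, and they read bits of $y$ that falsify that clause. By Lemma 3.1(i), every $\rho$ with $c_\rho>0$ falsifies it. So the sum is 0 and $\tilde\mu(X)\le\eta$.

For (c), a set decided by a tree of depth $T$ is a disjoint union of at most $2^T$ basic sets. Its measure is at least $-2^T\eta\ge-2^{-T}$.

The result now follows from Theorem 3.3. □

## 4 Lower Bounds and Separations for Threshold and Frege Proofs

In this section $F$ is the Tseitin formula with $n$ variables. By Proposition 2.3 we may take $d=\Omega(n)$, so that $db=\Omega(N)$. The formula $F_y$ has $O(nm^\Delta)$ clauses.

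**Corollary 4.1.** *Let $k\ge1$ and $b=100k\lceil\log(nk)\rceil$. For almost all $y$, the formula $F_y$ has $N^{O(k)}$ clauses and all its Th($k$) refutations satisfy $\log S\cdot\log\tau=\Omega(N^2)$.*

*Proof.* For large $n$ we have $(N+1)^{k+1}\le2^{b/8}$. Apply Proposition 2.1 and Theorem 3.4. □

This proves Theorem 1.1, since the sizes $n$ of the available Tseitin formulas have bounded gaps.

The corollary applies to CP($k$) and to the degree $k$ Lovász–Schrijver systems, with or without squares. In those systems one inference may add $N^{O(k)}$ terms, each obtained from at most two premises. Splitting such an inference into binary steps multiplies the size by $N^{O(k)}$ and the rank by $O(k\log N)$. For fixed $k$, their refutations of rank $N^{2-\epsilon}$ therefore have size $2^{\Omega(N^\epsilon/\log N)}$.

**Corollary 4.2.** *For every $s\ge1$ there is $b=\Theta(\log(sn))$ such that, for almost all $y$, the formula $F_y$ has $(sn)^{O(1)}$ clauses and every refutation of it whose lines are circuits of size $s$ satisfies $\log S\cdot\log\tau=\Omega(N^2)$. The same holds for refutations of line size $s$ in any fixed Frege system.*

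*Proof.* Circuits of size $s$ compute $2^{O(s\log(s+N))}$ functions, so Theorem 3.4 applies once $b$ is a large enough multiple of $\log(sn)$. A Frege rule has a bounded number of premises. Forming their conjunction one premise at a time gives fan-in 2, and changes $s$, $S$ and $\tau$ by constant factors. □

**Remark.** The formulas $F_y$ are random, but the same bounds hold for the explicit formula $\mathrm{Lift}_m(F)$, with $N$ still denoting the number of pointer variables. Substituting a good $y$ into a refutation of $\mathrm{Lift}_m(F)$ does not increase degree, circuit size, size or unfolded size.

The hard formulas become easy when the degree is raised by a logarithmic factor.

**Theorem 4.3.** *The formulas of Corollary 4.1 have tree-like Th($k'$) refutations of size $N^{O(k)}$ and rank $O(k\log N)$, for some $k'=O(k\log N)$. Every dag-like Th($k$) refutation of them with rank at most $N^{2-\epsilon}$ has size $2^{\Omega(N^\epsilon)}$.*

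*Proof.* The lower bound is Corollary 4.1. For the upper bound, take $k'=\Delta b$. For a clause $D$ of $F$, let $V_D(x)$ indicate that $z(x,y)$ falsifies $D$. It depends on $\Delta b$ variables.

For each assignment $\pi$ to a prefix of those variables, consider the line $-1_\pi V_D\ge0$, which has degree at most $k'$ after multilinearization. If $\pi$ sets all the variables, this line is a clause of $F_y$ or a tautology. Otherwise it follows from the lines for the two one-bit extensions of $\pi$. This derives $-V_D\ge0$ in rank $\Delta b$.

Add these inequalities along a balanced binary tree. The result is $-\sum_DV_D\ge0$, which is false everywhere because $F$ is unsatisfiable. □

## 5 Lines with Randomized Protocols

The lines of a $T^{cc}(2)$ proof do not form a small family, so we keep the tables as variables. Two further changes are needed. Errors of the protocols are magnified by $\|\psi\|_1$, which we control by Proposition 2.3. We also cannot afford to make the error tiny at every step of a path, so we use the backtracking walk of Feige, Raghavan, Peleg and Upfal [11].

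**Theorem 5.1.** *Let $F$ be the Tseitin formula with $n$ variables, and let $m$ be the least power of two that is at least $(n+1)^{16}$. For every $C\ge1$, every $T^{cc}(2,C)$ refutation of $\mathrm{Lift}_m(F)$ with size $S$ and rank $r$ satisfies*
$$r\log S=\Omega(n^2/C^4).$$

The formula has size $n^{O(1)}$, and it has resolution refutations of rank $O(n\log n)$. Throughout the section, one player holds $x$ and the other holds $y$. The *height* of a line is the rank of its derivation.

**Lemma 5.2.** *Let $T\ge1$ and $0<\delta\le1/2$, and let $v$ be a line whose height lies in $(jT,(j+1)T]$. There is a randomized protocol of cost $O(C(T+\log(1/\delta)))$ that, on each input in $A_v$, outputs a false line of height at most $jT$ with probability at least $1-\delta$.*

*Proof.* Unfold the derivation of $v$, stopping at lines of height at most $jT$. The resulting tree has depth at most $T$. Below each leaf attach an infinite path of copies of its line. Every false node now has a false child.

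The players walk for $M=\lceil2T+50\ln(1/\delta)\rceil$ steps, starting at the root. In each step they evaluate the current node and its children, each with error at most $1/30$ and with fresh coins. If the current node appears true, they move to its parent. Otherwise they move to the first child that appears false. If the required move does not exist, they stay. If they finish at an original leaf or at one of its copies, they output its line.

Let $\Phi$ be the depth of the current node minus twice the number of true nodes on the path from the root to it, endpoints included. On an input in $A_v$, initially $\Phi=0$. A step without errors increases $\Phi$ by 1, and no step decreases it by more than 1.

Given the past, each step contains an error with probability at most $1/10$. So, except with probability $e^{-M/50}\le\delta$, at most $M/5$ steps contain errors. In that case the final value is $\Phi\ge3M/5>T$.

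We have $\Phi\le T$ at every node of the original tree and at every copy of a true line. Hence the walk ends at a copy of a false leaf. □

*Proof of Theorem 5.1.* Let $\gamma>0$ be a small absolute constant, and put
$$d=\lfloor\gamma n/C\rfloor,\qquad T=\lfloor\gamma d/C\rfloor.$$
If $T<10$, then $n/C^2=O(1)$ and there is nothing to prove. Otherwise, for small $\gamma$, $n$ is large and $\Delta\le d<n/(2\Delta)$. Proposition 2.3 gives a degree $d$ pseudo-distribution with $\|\psi\|_1\le\Lambda=2^{O(1+d^2/n)}$.

Let $\mu_z$ be uniform on the pairs $(x,y)$ with $z(x,y)=z$. For a real function $p(x,y)$ define
$$\tilde\mu(p)=\sum_z\psi(z)\,\mathbb E_{\mu_z}[p],$$
and identify sets with their indicators. Then $\tilde\mu(1)=1$ and $|\tilde\mu(p)|\le\Lambda\|p\|_\infty$.

Consider the set falsifying a clause of $\mathrm{Lift}_m(F)$. Its $\mu_z$-measure is $m^{-\Delta}$ if $z$ falsifies the corresponding clause of $F$, and 0 otherwise. So $\tilde\mu$ vanishes on it.

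For a rectangle we have $\tilde\mu(X\times Y)=\mathbb E_y\big[1_Y(y)\,\tilde{\mathbb E}[h_{X,y}]\big]$. Apply Lemma 3.1, and use the bound $h_{X,y}\le2^n$ for the exceptional $y$. This gives
$$\tilde\mu(X\times Y)\ge-\Lambda\big(12m^{-3d/32}+2^{n-K/2}\big)\ge-13\Lambda2^{-d}.$$

Put $\delta=2^{-T}/\Lambda$. Every protocol used below has cost at most $B=O(C(T+\log\Lambda))$. Each of $CT$, $C$ and $Cd^2/n$ is at most $\gamma d$. So for small $\gamma$ we have $B+\log\Lambda+T+4\le d$.

The acceptance probability $p$ of a protocol of cost $B$ is a convex combination of sums of at most $2^B$ rectangles. Hence
$$\tilde\mu(p)\ge-2^{-T}.\tag{4}$$

Let $\theta_j$ be the maximum of 0 and the values $\tilde\mu(A_u)$ over lines $u$ of height at most $jT$. Then $\theta_0=0$. Let $v$ have height in $(jT,(j+1)T]$. Let $P_u(x,y)$ be the probability that the protocol of Lemma 5.2 outputs $u$. The function $\sum_u1_{A_v}1_{A_u}P_u$ is pointwise within $\delta$ of $1_{A_v}$, so
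$$\tilde\mu(A_v)\le\sum_u\tilde\mu(1_{A_v}1_{A_u}P_u)+2^{-T}.$$

For each $u$, consider the following protocol. It evaluates $u$ and $v$, each with error at most $\delta$, and runs the walk. It accepts if $u$ appears false, unless $v$ also appears false and the walk outputs $u$. Its acceptance probability is pointwise within $2\delta$ of $1_{A_u}-1_{A_v}1_{A_u}P_u$. By (4),
$$\tilde\mu(1_{A_v}1_{A_u}P_u)\le\tilde\mu(A_u)+3\cdot2^{-T}.$$

With $\epsilon=4\cdot2^{-T}$, this gives $\theta_{j+1}\le S(\theta_j+\epsilon)$, and therefore $\theta_j\le(2S)^j\epsilon$. The last line has measure 1, so
$$\lceil r/T\rceil\log2S\ge T-2.$$

If $r>T$, this gives $r\log S=\Omega(T^2)$. If $r\le T$, it gives $\log S\ge T-3$, and then $r\ge\log S-1\ge T-4$. In both cases $r\log S=\Omega(T^2)=\Omega(n^2/C^4)$. □

## 6 Discussion

We have extended hardness escalation to dag-like proofs of almost quadratic rank, for Th($k$) of every degree, for lines that are arbitrary small circuits, and for $T^{cc}(2)$.

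The main problem is to obtain exponential bounds with no restriction on rank. Our argument loses a factor of $S$ at each restart, because one assignment may falsify many of the lines reached. A witness alone is unlikely to avoid this loss. A witness is essentially a lower bound for Sherali–Adams proofs with small coefficients and with extension variables for the lines, and Sherali–Adams proofs with small coefficients do not simulate resolution [13].

Second, our base formulas must be hard for Sherali–Adams. We do not know whether large resolution width suffices. We also do not know how to extend Theorem 5.1 to $T^{cc}(k)$ for $k\ge3$.

No size bound of this kind can hold for the systems $R^{cc}(k)$ of [3], in which the players need only trace a false line back to a false premise. Given clauses $D_1,\dots,D_M$, let $L_j$ state that one of $D_1,\dots,D_{j-1}$ is false. Then $L_M$ follows from $D_M$, each $L_j$ follows from $D_j$ and $L_{j+1}$, and $L_1$ is the constant false. Evaluating $D_j$ identifies a false premise. So every unsatisfiable CNF formula has an $R^{cc}(2)$ refutation of linear size.

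Finally, Corollary 4.2 escalates hardness to a class of lines that contains general circuits, but only by making the formula longer than any line. For semantic proofs this is unavoidable, since otherwise one line could hold the conjunction of all the clauses. The corollary therefore gives no lower bound for unrestricted Frege proofs.
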